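\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\title{The Free Boundary of a Plurisubharmonic Envelope}
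\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the plurisubharmonic envelope of a smooth obstacle in a K\"ahler class on a compact manifold. In complex dimension one, the boundary of the contact set is described by a theorem of Caffarelli. We prove the corresponding theorem in every dimension. Near a boundary point at which the obstacle is strictly plurisubharmonic, the contact set is either asymptotically contained in hyperplanes, or diffeomorphic to a convex set with non-empty interior. In the second case the blow-up is unique, and is a multiple of the squared distance to a tube over a convex cone.

It follows that, at almost every time below the Seshadri constant, the Hele-Shaw flow of a K\"ahler manifold has Lipschitz boundary away from a closed set of real codimension at least two. The dichotomy holds for $\mathcal C^{1,1}$ solutions for any subequation defined by Laplacians along planes, and it fails for quaternionic plurisubharmonic functions.
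\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\phi$ be a smooth function with $\Delta\phi>0$, and let $\psi\le\phi$ be a subharmonic function that is harmonic wherever $\psi<\phi$. The central fact about the contact set $K=\{\psi=\phi\}$ is Caffarelli's dichotomy \cite{Caf77,Caf98}. At each point of $\partial K$, either $K$ is bounded by a $\mathcal C^1$ hypersurface, or the part of $K$ within distance $r$ lies in a slab of width $o(r)$. The regularity theory of weak Hele-Shaw flows rests on this statement.

In several complex variables one asks that $\psi$ be plurisubharmonic, and that it solve the homogeneous Monge-Amp\`ere equation off $K$. The contact set then carries the equilibrium measure, which governs the asymptotics of Bergman kernels \cite{Berman}. On a compact K\"ahler manifold such an envelope is known to be $\mathcal C^{1,1}$ \cite{Berman,Tosatti,ChuZhou}. But the linearised equation may be elliptic along only one complex direction, and there is no Harnack inequality. So the classical methods for studying $\partial K$ do not apply.

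\begin{center}
*
\end{center}

Ross-Witt Nystr\"om \cite{RWNmin} proved a version of Kiselman's minimum principle for the convex subequations $F$ of Harvey-Lawson \cite{HL}. Their stated aim was a Hele-Shaw flow built from $F$-subharmonic functions, Legendre dual to a Dirichlet problem for a product subequation. The moving front of such a flow is the free boundary in an obstacle problem for $F$. In this paper we determine the local shape of this free boundary for a class of subequations that includes the plurisubharmonic one.

\begin{definition*}
Let $\mathcal A$ be a non-empty compact set of semipositive symmetric $N\times N$ matrices of trace one. For a symmetric matrix $H$ put
$$m(H):=\min_{a\in\mathcal A}\tr(aH).$$
We call the subequation $F=\{H:m(H)\ge0\}$ \emph{planar} if every $a\in\mathcal A$ has rank at most two.
\end{definition*}

The main example is the subequation $\mathcal P^{\C}$ of plurisubharmonic functions on $\C^n=\R^{2n}$, which is defined by the Laplacians along complex lines.

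\begin{definition*}
Let $X\subset\R^N$ be open and let $\phi\in\mathcal C^\infty(X)$ satisfy $m(\Hess\phi)>0$. A \emph{solution of the obstacle problem} is a function $\psi\in\mathcal C^{1,1}_{loc}(X)$ with $\psi\le\phi$ such that
\begin{enumerate}
\item $m(\Hess\psi)\ge0$ almost everywhere on $X$,
\item $m(\Hess\psi)=0$ almost everywhere on $\Omega:=\{\psi<\phi\}$.
\end{enumerate}
Its \emph{contact set} is $K:=\{\psi=\phi\}$, and $\partial K$ denotes the boundary of $K$ in $X$.
\end{definition*}

\begin{definition*}
A set $K$ is \emph{thin} at $x$ if for every $\epsilon>0$ and all sufficiently small $r$, the set $K\cap B_r(x)$ lies within distance $\epsilon r$ of some hyperplane through $x$. The hyperplane may depend on $r$.
\end{definition*}

\begin{maintheorem}[Dichotomy for the Free Boundary]
Let $F$ be planar, let $\psi$ be a solution of the obstacle problem, and let $x_0\in\partial K$. Then exactly one of the following holds.
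\begin{enumerate}
\item (Regular point) In suitable orthonormal coordinates $(x',x_N)$ near $x_0$,
$$K=\{x_N\le f(x')\}$$
where $f$ is Lipschitz and $f(x')-c|x'|^2$ is concave for some constant $c$.
\item (Singular point) $K$ is thin at $x_0$.
\end{enumerate}
The singular points form a closed subset of $X$ of Hausdorff dimension at most $N-1$.
\end{maintheorem}

In particular, near any boundary point of positive upper density, a smooth change of coordinates makes $K$ convex. Unlike in the classical case, corners do occur. In the complex case we can say exactly which ones.

\begin{theorem}[Blow-ups in the Complex Case]\label{thm:blowup}
Let $F=\mathcal P^{\C}$ and let $x_0$ be a regular point. There are complex affine coordinates $z$ centred at $x_0$ with $\phi_{j\bar k}(0)=\delta_{jk}$, and a closed convex cone $C\subsetneq\R^n$ with non-empty interior, such that the tangent cone of $K$ at $x_0$ is $C+i\R^n$ and
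$$\phi(z)-\psi(z)=2\dist(\Re z,C)^2+o(|z|^2).$$
Every such cone arises from some solution.
\end{theorem}

When $n=1$ the cone $C$ is a half-line, and we recover Caffarelli's $\mathcal C^1$ boundary. In every dimension both theorems apply to envelopes on compact K\"ahler manifolds (Corollary \ref{cor:equilibrium}).

\begin{center}
*
\end{center}

Now let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $Y\subsetneq M$ be a non-empty closed complex submanifold, for instance a point. Let $\psi_t$ be the supremum of the $\omega$-plurisubharmonic functions $\psi\le0$ with $\psi\le t\log\dist(\cdot,Y)^2+O(1)$. The sets
$$\Omega_t:=\{\psi_t<0\}$$
form the \emph{Hele-Shaw flow} from $Y$ (see \cite{RWNdiscs,RWNtubular}). We write $t_*$ for the Seshadri constant of $Y$, whose definition is recalled in Section \ref{sec:HS}.

\begin{theorem}[Regularity of the Hele-Shaw Flow]\label{thm:HS}
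For every $t\in(0,t_*)$, the Main Theorem and Theorem \ref{thm:blowup} apply to $K_t:=M\setminus\Omega_t$ along its whole boundary. For almost every $t\in(0,t_*)$, this boundary has finite $(2n-1)$-dimensional Hausdorff measure, and its singular set has Hausdorff dimension at most $2n-2$.
\end{theorem}

Through the minimum principle there is a similar statement for the initial velocity of a geodesic in the space of K\"ahler metrics (Corollary \ref{cor:geodesic}).\\

The main step of the proof is to show that blow-ups of $\phi-\psi$ are convex at any point where $K$ is not thin. To see the difficulty, imagine $\Omega$ foliated by complex curves along which $\psi$ is harmonic. Information travels only along these leaves, so we must exclude leaves that pass very close to $K$ without ending on it.

We measure how far $\psi$ is from being harmonic on a disc of given radius and direction by the excess of its circular mean. Each such excess is a bounded subsolution of the linearised equation. Because the Green function of the plane grows logarithmically, a thick contact set forces the excess to be positive in \emph{every} direction. On the other hand, along a long leaf the excess at small radii is mostly small in \emph{some} direction. Thus each new scale at which $K$ is thick increases a bounded subsolution by a definite amount, and this can happen only finitely many times. The actual argument needs no foliation, and uses only the maximum principle.\\

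\noindent{\bf Comparison with other work: }The outline of convexity, blow-up and directional monotonicity is Caffarelli's \cite{Caf77,Caf98}, as is the barrier in Lemma \ref{lem:barrier}. His theory was extended to convex uniformly elliptic equations by Lee \cite{Lee} and Figalli-Shahgholian \cite{FS}. Obstacle problems for the real Monge-Amp\`ere equation with positive right hand side are treated by Savin \cite{Savin}; see \cite{HanHuang} for recent work. The use of second differences as subsolutions is familiar from Bedford-Taylor \cite{BT} and from the Evans-Krylov theorem. The idea of estimating the singular points of all times at once is taken from Monneau \cite{Monneau} and Figalli-Ros-Oton-Serra \cite{FRS}. The main new ingredient here is Proposition \ref{prop:decay}, which replaces the Harnack inequality.

For $n\ge2$, Ross-Witt Nystr\"om \cite{RWNtubular} showed that the flow $\Omega_t$ is smooth for small $t$. The free boundary has also been studied in the presence of a circle action, in connection with partial Bergman kernels \cite{RossSinger}. We know of no earlier description of its local shape without smallness or symmetry. Note that one cannot assume the solutions have maximal rank, since this fails for the Dirichlet problem over the disc \cite{RWNrank} and for geodesics \cite{XiaoYao,GuoSheng}.\\

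\noindent{\bf Possible Extensions and Future Directions: }We bound the dimension of the singular set, but do not prove that it is rectifiable. Nor do we know whether it is empty for generic data, as Schaeffer conjectured for the Laplacian (see \cite{Monneau,FRS}). Some hypothesis like planarity is needed, since the Main Theorem fails in the quaternionic case. It would be interesting to characterise the convex subequations for which it holds.\\

\noindent{\bf Organization: }Section \ref{sec:obstacle} sets up the linearised operator and blow-ups, and Section \ref{sec:examples} has examples showing that the results are sharp. Convexity of blow-ups is proved in Section \ref{sec:convexity} and the Main Theorem in Section \ref{sec:real}. Section \ref{sec:complex} treats the complex case and the applications. A covering lemma is left to Appendix \ref{appendix}.

\section{Subequations and the Obstacle Problem}\label{sec:obstacle}

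\subsection{Planar subequations}

We write $B_r(x)$ for an open ball, $B_r:=B_r(0)$, and $\fint$ for an average. Matrices carry the operator norm, so $|\tr(aH)|\le\|H\|$ for $a\in\mathcal A$.

\begin{example}\
\begin{enumerate}
\item The orthogonal projections onto real lines define the subequation $\mathcal P$ of convex functions.
\item One half of the projections onto complex lines define $\mathcal P^{\C}$. Here $m(\Hess\psi)$ is twice the least eigenvalue of $(\psi_{j\bar k})$.
\item One half of the projections onto all real planes define the $2$-plurisubharmonic functions.
\item If $F$ and $G$ are planar then so is the product $F\#G$ of \cite{RWNmin}, since pushing a matrix forward to a slice does not increase its rank.
\end{enumerate}
\end{example}

Fix a solution $\psi$ of the obstacle problem and set
$$u:=\phi-\psi\ge0.$$
Both $u$ and $\nabla u$ vanish on $K$. When studying a point of $\partial K$ we translate and rescale so that this point is $0$ and $\overline B_1\subset X$. We then choose $\lambda>0$ and $\Lambda\ge1$ so that on $B_1$, for all unit vectors $e$,
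\begin{equation}\label{eq:normal}
\begin{gathered}
m(\Hess\phi)\ge\lambda,\\
\|\Hess\psi\|,\ \|\Hess u\|,\ \|\partial_e\Hess\phi\|,\ \|\partial_e^2\Hess\phi\|\le\Lambda.
\end{gathered}
\end{equation}

\subsection{The linearised operator}

For almost every $x\in\Omega$ choose $a(x)\in\mathcal A$ with $\tr(a(x)\Hess_x\psi)=0$. For a semiconvex function $v$ define
$$Lv(x):=\tr(a(x)\Hess_xv).$$
Inequalities involving $L$ are always meant almost everywhere on $\Omega$. We never integrate them, so the choice of $a(x)$ need not be measurable.

\begin{lemma}[Maximum principle]\label{lem:max}
If $v$ is semiconvex near $x_0\in\Omega$ and $Lv\ge c$ there for a constant $c>0$, then $x_0$ is not a local maximum of $v$.
\end{lemma}
\begin{proof}
Otherwise $v-\frac c4|x-x_0|^2$ has a strict local maximum at $x_0$. By Jensen's lemma and Alexandrov's theorem \cite[Appendix]{CIL}, every neighbourhood of $x_0$ contains a set of positive measure on which $\Hess v\le\frac c2\Id$. On this set $Lv\le c/2$, a contradiction.
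\end{proof}

For $y\in\R^N$ put
$$D_yu:=u(\cdot+y)-u,\qquad D^2_yu:=u(\cdot+y)+u(\cdot-y)-2u.$$

\begin{lemma}[Basic properties of $L$]\label{lem:basic}
The following hold wherever the translates involved stay in $B_1$.
\begin{enumerate}
\item $L\psi=0$, $Lu\ge\lambda$ and $L|x-x_0|^2=2$.
\item $L(\psi*\mu)\ge0$ for every compactly supported probability measure $\mu$.
\item $LD_yu\le\Lambda|y|$ and $LD_y^2u\le\Lambda|y|^2$. Both $D_yu$ and $D_y^2u$ are non-negative on $K$.
\item If $v_1,v_2$ are semiconvex with $Lv_i\ge0$, then the same is true of $\max\{v_1,v_2\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is immediate. For each fixed $a\in\mathcal A$ the inequality $\tr(a\Hess\psi)\ge0$ is preserved by convolution. Using a countable dense set of $a$, we get $m(\Hess(\psi*\mu))\ge0$ almost everywhere, which gives (2). By (1) and (2) we have $LD_yu\le LD_y\phi$ and $LD^2_yu\le LD^2_y\phi$, so (3) follows from \eqref{eq:normal}. Finally, the Hessian of a maximum agrees at almost every point with that of one of the two functions.
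\end{proof}

\begin{lemma}[Barrier]\label{lem:barrier}
Let $g$ be $\mathcal C^{1,1}$ on a closed ball $\overline B_\rho(x_0)\subset X$ and let $c>0$. Suppose that in this ball
$$Lg\le-c,\qquad g\ge0\text{ on }K,\qquad g\ge-c\rho^2/4.$$
Then $g(x_0)\ge0$.
\end{lemma}
\begin{proof}
The function $G=g+\frac c4|x-x_0|^2$ has $LG\le-c/2$. By Lemma \ref{lem:max} its minimum over the ball is attained on $K$ or on the boundary sphere, and $G\ge0$ on both.
\end{proof}

Taking $g=-u$ and $x_0\in\Omega$, and then passing to the closure, gives the non-degeneracy estimate
\begin{equation}\label{eq:nondeg}
\max_{\overline B_\rho(x_0)}u\ge\lambda\rho^2/4\quad\text{ for }x_0\in\overline\Omega\text{ with }\overline B_\rho(x_0)\subset B_1.
\end{equation}

\subsection{Blow-ups}

\begin{lemma}[Limits of solutions]\label{lem:limits}
Let $\psi_j$ be solutions with obstacles $\phi_j$ and locally uniformly bounded Hessians. Suppose $\psi_j\to\psi_0$ and $\phi_j\to\phi_0$ locally uniformly, where $\phi_0$ is smooth and $m(\Hess\phi_0)>0$. Then $\psi_0$ is a solution with obstacle $\phi_0$.
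\end{lemma}
\begin{proof}
The Hessians converge weakly, so $\psi_0\in\mathcal C^{1,1}_{loc}$ and $m(\Hess\psi_0)\ge0$. Suppose $\psi_0$ is twice differentiable at a point $x_0$ with $\psi_0(x_0)<\phi_0(x_0)$, and that $m(\Hess_{x_0}\psi_0)>0$. Then there is a quadratic $q$ with $m(\Hess q)>0$ such that $q-\psi_0$ has a strict local maximum at $x_0$. For large $j$ the function $q-\psi_j$ has a local maximum in $\{\psi_j<\phi_j\}$. This contradicts Lemma \ref{lem:max} for $\psi_j$.
\end{proof}

The rescaled function $u_r(x):=r^{-2}u(rx)$ comes from a solution on $B_{1/r}$ with obstacle
$$\phi_r(x)=r^{-2}\big(\phi(rx)-\phi(0)-r\nabla\phi(0)\cdot x\big).$$
The bounds \eqref{eq:normal} persist on $B_{1/r}$, and the bound on $\partial_e\Hess\phi_r$ improves to $\Lambda r$. Every sequence of radii tending to zero has a subsequence $r_j$ along which $u_{r_j}$ converges in $\mathcal C^1_{loc}(\R^N)$.

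\begin{definition}[Blow-ups]
We call such a limit $u_0$ a \emph{blow-up}, and write
$$\phi_0(x):=\tfrac12x^t(\Hess_0\phi)x,\qquad\psi_0:=\phi_0-u_0,\qquad K_0:=\{u_0=0\}.$$
\end{definition}

By Lemma \ref{lem:limits}, $\psi_0$ is a solution on $\R^N$, and its Hessian is bounded. Any limit of points $x_j\in r_j^{-1}K$ lies in $K_0$. By \eqref{eq:nondeg}, we have $0\in\partial K_0$, and each point of $\Int K_0$ lies in $r_j^{-1}K$ for large $j$.

\section{Examples}\label{sec:examples}

\subsection{Example I}\label{ex:I}
Let $C\subset\R^n$ be any non-empty closed convex set. On $\C^n$ write $x=\Re z$ and put
$$\phi=2|x|^2,\qquad\psi=\sup_{y\in C}\,(4x\cdot y-2|y|^2)=\phi-2\dist(x,C)^2.$$
Then $\psi$ is convex, $\mathcal C^{1,1}$, and affine along the rays normal to $C$. So it is a solution for $\mathcal P^{\C}$, with $\phi_{j\bar k}=\delta_{jk}$ and $K=C+i\R^n$. Thus for $n\ge2$ the free boundary need be no smoother than the boundary of a convex set. This also proves the last sentence of Theorem \ref{thm:blowup}.

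\subsection{Example II}
On $\C^2$ let $\phi=|z|^2$ and
$$u=(|z_1|-|z_2|)_+^2,\quad\text{ so that }\psi=2|z_1z_2|\text{ on }\Omega=\{|z_1|>|z_2|\}.$$
As a function of $(\log|z_1|,\log|z_2|)$, $\psi$ is $\mathcal C^1$ and piecewise convex, hence convex. So $\psi$ is plurisubharmonic. It is maximal on $\Omega$, being constant on the curves $z_1z_2=c$. The contact set $\{|z_1|\le|z_2|\}$ has density $1/2$ at the origin. It is invariant under $z\mapsto-z$, so it is not the region below a graph.

Here $\psi$ is locally Lipschitz but not $\mathcal C^{1,1}$. Hence the $\mathcal C^{1,1}$ hypothesis cannot be dropped from the local statement.

\subsection{Example III}
On $\mathbb H^2=\R^8$ let $\mathcal A$ consist of one quarter of the projections onto quaternionic lines. These have rank four. Let $\phi=|q|^2$ and
$$u=\frac{(|q_1|^2-|q_2|^2)_+^2}{|q|^2}.$$
This is homogeneous of degree two and $\mathcal C^{1,1}$ on the unit sphere, so it is $\mathcal C^{1,1}$. On $\Omega\setminus\{q_2=0\}$ we have $\psi=4/h$, where $h=|q_1|^{-2}+|q_2|^{-2}$. The function $h$ is harmonic along every line $\zeta\mapsto q+(c_1\zeta,c_2\zeta)$, so along such a line
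$$\Delta_\zeta\psi=8h^{-3}|\nabla_\zeta h|^2\ge0.$$
At $\zeta=0$ the vector $\nabla_\zeta h\in\R^4$ depends linearly on $(c_1,c_2)\in\R^8$, so it vanishes for some line. Thus $\psi$ is a solution, with contact set $\{|q_1|\le|q_2|\}$. As in Example II, the origin is neither regular nor singular. So the Main Theorem is false for quaternionic plurisubharmonic functions.

\section{Convexity of Blow-ups}\label{sec:convexity}

From now on $F$ is planar. We keep the normalisation \eqref{eq:normal} and set
$$d(r):=m\left(\fint_{B_r}\Hess\psi\right)\ge0.$$
Since $\Hess\psi=\Hess\phi$ almost everywhere on $K$,
\begin{equation}\label{eq:density}
d(r)\ge\lambda\,|K\cap B_r|/|B_r|.
\end{equation}
The goal of this section is to show that blow-ups are convex unless $d(r)\to0$.

\subsection{Circular means}

Let $\mathcal T$ be the compact set of linear maps $T:\R^2\to\R^N$ with $TT^t\in\mathcal A$. Each has $\|T\|\le1$. As $F$ is planar, every $a\in\mathcal A$ equals $TT^t$ for some $T\in\mathcal T$. Define
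\begin{align*}
s_{T,r}(x)&:=r^{-2}\left(\fint_{|\zeta|=r}\psi(x+T\zeta)-\psi(x)\right),\\
b_r(x)&:=r^{-2}\left(\fint_{B_{2r}(x)}\psi-\psi(x)\right).
\end{align*}
These are $\mathcal C^{1,1}$ functions of $x$. We use them only where all the points involved lie in $B_1$.

Put $f_T:=\tr(TT^t\Hess\psi)$, so that $0\le f_T\le\Lambda$. Green's formula in the plane, applied to mollifications of $\psi$, gives for almost every $x$
\begin{equation}\label{eq:green}
s_{T,r}(x)=\frac1{2\pi r^2}\int_{|\zeta|<r}\log\frac r{|\zeta|}\,f_T(x+T\zeta)\,d\zeta.
\end{equation}
The kernel in \eqref{eq:green} has total mass $1/4$.

\begin{lemma}[Basic properties of means]\label{lem:means}\
\begin{enumerate}
\item $0\le s_{T,r}\le\Lambda$ and $|b_r|\le2\Lambda$.
\item $Ls_{T,r}\ge0$ and $Lb_r\ge0$.
\item $|\nabla s_{T,r}|\le\Lambda/r$ and $|s_{T,r}-s_{T',r}|\le\Lambda\|T-T'\|$.
\item For each $\eta\in(0,1)$ there is a $\kappa=\kappa(\eta,\Lambda,N)>0$ such that for almost every $x\in\Omega$,
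$$a(x)=TT^t\ \text{ and }\ s_{T,r}(x)\ge\eta\quad\Longrightarrow\quad Lb_r(x)\ge\kappa r^{-2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from \eqref{eq:green} and Taylor's theorem, and (2) from Lemma \ref{lem:basic}. Adding an affine function to $\psi$ does not change $s_{T,r}$. So for (3) we may assume $\nabla\psi(x)=0$. Then $|\nabla\psi|\le\Lambda r$ on $B_r(x)$, which gives both bounds.

For (4), the gradient bound shows that $s_{T,r}\ge\eta/2$ on the ball of radius $\eta r/(2\Lambda)$ about $x$. Integrating \eqref{eq:green} over $B_r(x)$ then gives
$$\frac\eta2\left(\frac\eta{2\Lambda}\right)^N|B_r|\le\int_{B_r(x)}s_{T,r}\le\frac14\int_{B_{2r}(x)}f_T.$$
Since $L\psi=0$ and $a(x)=TT^t$, we have $Lb_r(x)=r^{-2}\fint_{B_{2r}(x)}f_T$, and (4) follows.
\end{proof}

The next lemma is where planarity is essential.

\begin{lemma}[Positivity in every direction]\label{lem:recurrence}
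For each $\delta>0$ there is a $Q=Q(\delta,\Lambda,N)>1$ with the following property. If $d(r)\ge\delta$ and $(Q+4)r<1$, then
$$s_{T,Qr}\ge Q^{-2}\ \text{ on }\overline B_r\ \text{ for all }T\in\mathcal T.$$
\end{lemma}
\begin{proof}
Let $S=(Qr)^2s_{T,Qr}$ and $x\in\overline B_r$. Since $\|\Hess S\|\le2\Lambda$,
$$S(x)\ge\fint_{B_{3r}(x)}S-9\Lambda r^2.$$
For $|\zeta|<r$ the ball $B_{3r}(x+T\zeta)$ contains $B_r$, so the average of $f_T$ over it is at least $3^{-N}\delta$. Apply \eqref{eq:green} with radius $Qr$ and keep only these $\zeta$. This gives
$$\fint_{B_{3r}(x)}S\ge\tfrac12\,3^{-N}\delta r^2\log Q.$$
If $Q$ is chosen with $\frac123^{-N}\delta\log Q\ge9\Lambda+1$, then $S(x)\ge r^2$ as required.
\end{proof}

\subsection{Decay of subsolutions}

\begin{proposition}\label{prop:decay}
Assume $\limsup_{r\to0}d(r)>0$. Then for every $R\in(0,1)$ there is a $\rho\in(0,R)$ with the following property. If $w\in\mathcal C^{1,1}(B_R)$ satisfies
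$$Lw\ge0,\qquad w\le0\text{ on }K\cap B_R,\qquad w\le1,$$
then $w\le1/2$ on $B_\rho$.
\end{proposition}
\begin{proof}
We first fix some constants, none of which depends on $w$. Take $0<\delta<\limsup_{r\to0}d(r)$ and let $Q$ be as in Lemma \ref{lem:recurrence}. Put $\eta=Q^{-2}/4$ and let $\kappa$ be as in Lemma \ref{lem:means}(4). Choose a finite set $\mathcal T'\subset\mathcal T$, with $J$ elements say, such that every element of $\mathcal T$ is within $\eta/\Lambda$ of $\mathcal T'$. Set $A=4J\Lambda$, choose an integer $k\ge A/\eta$, and set $\gamma=\eta/(8k\Lambda)$. Take $\epsilon\in(0,1)$ so small that
\begin{equation}\label{eq:epsilon}
2A\epsilon^2\le\eta/2\quad\text{ and }\quad4AQ^2\epsilon^2<\gamma\kappa.
\end{equation}
Finally choose radii $r_0>r_1>\dots>r_k$ with
$$(2Q+4)r_0<R,\qquad r_{j+1}\le\epsilon r_j,\qquad d(r_j)\ge\delta.$$
We will show that $\rho=r_k$ works.

For $0\le j\le k$ define, on $\overline B_{r_0}$,
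$$\sigma_{T,j}:=\max_{j\le i\le k}s_{T,Qr_i},\qquad v_j:=\sum_{T\in\mathcal T'}\sigma_{T,j}.$$
Each $v_j$ is semiconvex, with $Lv_j\ge0$ and $0\le v_j\le A/4$. Let $w_+=\max\{w,0\}$ and
$$\mu_j:=\max_{\overline B_{r_j}}\,(Aw_++v_j).$$

\noindent{\bf Claim: }For $0\le j<k$ we have $\mu_{j+1}\le\max\{A/4+\eta,\ \mu_j-\eta\}$.\\

Assume this for now. As $\mu_0\le5A/4$ and $k\eta\ge A$, induction gives $\mu_k\le A/4+\eta\le A/2$. Hence $w\le1/2$ on $B_{r_k}$.

To prove the claim, consider on $\overline B_{r_j}$ the semiconvex function
$$\Phi:=Aw_++v_{j+1}+\gamma\sum_{i=j+1}^kb_{Qr_i}-2A\frac{|x|^2}{r_j^2}.$$
Its third term has modulus at most $\eta/4$. Thus $\Phi(0)\ge-\eta/4$, whereas $\Phi\le-3A/4+\eta/4<-\eta/4$ on the boundary sphere. So $\Phi$ attains its maximum at an interior point $x_0$. Comparing $\Phi(x_0)$ with the values of $\Phi$ on $\overline B_{r_{j+1}}$, and using \eqref{eq:epsilon}, we get
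\begin{equation}\label{eq:step}
\mu_{j+1}\le\Phi(x_0)+\frac\eta4+2A\epsilon^2\le Aw_+(x_0)+v_{j+1}(x_0)+\eta.
\end{equation}

\noindent{\bf Case 1: }$x_0\in K$. Then $w_+(x_0)=0$, and \eqref{eq:step} gives $\mu_{j+1}\le A/4+\eta$.\\

\noindent{\bf Case 2: }$\sigma_{T,j+1}(x_0)\le2\eta$ for some $T\in\mathcal T'$. Lemma \ref{lem:recurrence} gives $\sigma_{T,j}(x_0)\ge4\eta$. Every other summand of $v_j$ is at least the corresponding summand of $v_{j+1}$. Hence $v_j(x_0)\ge v_{j+1}(x_0)+2\eta$, and \eqref{eq:step} gives $\mu_{j+1}\le\mu_j-\eta$.\\

\noindent{\bf Case 3: }$x_0\in\Omega$ and $\sigma_{T,j+1}(x_0)>2\eta$ for all $T\in\mathcal T'$. These finitely many inequalities persist on a neighbourhood of $x_0$. By Lemma \ref{lem:means}(3), on this neighbourhood $\sigma_{T,j+1}>\eta$ for all $T\in\mathcal T$. At almost every point $x$ of it, write $a(x)=TT^t$. Then $s_{T,Qr_i}(x)>\eta$ for some $i>j$. So Lemma \ref{lem:means}(2,4) and \eqref{eq:epsilon} give
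$$L\Phi(x)\ge\frac{\gamma\kappa}{(Q\epsilon r_j)^2}-\frac{4A}{r_j^2}>0.$$
This contradicts Lemma \ref{lem:max}. Thus Case 3 does not occur, and the claim is proved.
\end{proof}

\begin{corollary}[Convexity of blow-ups]\label{cor:convex}
If $\limsup_{r\to0}d(r)>0$ then every blow-up is convex.
\end{corollary}
\begin{proof}
For $0<|y|<1/2$ consider on $B_{1/2}$ the function
$$w_y:=-|y|^{-2}D^2_yu+\frac\Lambda\lambda u.$$
By Lemma \ref{lem:basic} we have $Lw_y\ge0$, and $w_y\le0$ on $K$. Moreover $w_y$ is bounded above independently of $y$. Let $\epsilon>0$. Repeated use of Proposition \ref{prop:decay} gives a $\rho>0$, independent of $y$, such that $w_y\le\epsilon$ on $B_\rho$. Hence $D_y^2u\ge-\epsilon|y|^2$ on $B_\rho$. So any blow-up satisfies $D_y^2u_0\ge0$ on $\R^N$ for all $y$.
\end{proof}

\section{The Free Boundary in the Real Case}\label{sec:real}

\subsection{Reduction to a convex blow-up}

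\begin{proposition}\label{prop:reduction}
If $K$ is not thin at $0$, then there is a convex blow-up $u_0$ such that $K_0$ has non-empty interior.
\end{proposition}
\begin{proof}
There are $\epsilon>0$ and $r_j\to0$ such that $r_j^{-1}K\cap B_1$ is not within distance $\epsilon$ of any hyperplane through $0$. Let $u_0$ be a blow-up along a subsequence. Then $K_0$ contains $0$ and lies in no hyperplane. So it is enough to show that $u_0$ is convex. By Corollary \ref{cor:convex} we need only rule out that $d(r)\to0$.

Suppose that $d(r)\to0$. By weak convergence of Hessians, $m(\fint_{B_R}\Hess\psi_0)=0$ for every $R$. Since $\tr(a\Hess\psi_0)\ge0$ for all $a\in\mathcal A$, the compact sets
$$\{a\in\mathcal A:\tr(a\Hess\psi_0)=0\text{ almost everywhere on }B_R\}$$
are non-empty. They decrease with $R$, so they have a common element $a=TT^t$. By mollification, $\zeta\mapsto\psi_0(x+T\zeta)$ is then harmonic for every $x$.

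For each $y$ the second difference $D_y^2\psi_0$ is bounded. By Liouville's theorem it is invariant under translation by any $e$ in the image of $T$. Thus $\partial_e\psi_0$ is continuous with vanishing second differences, and so is affine. Therefore $\partial_eu_0$ is an affine function that vanishes on $K_0$, and it must be identically zero. As this holds for all $e$ in the image of $T$, we get
$$0=\tr(a\Hess u_0)=\tr(a\Hess\phi_0)\ge\lambda,$$
which is absurd.
\end{proof}

\subsection{Monotonicity and semiconcavity}

\begin{proposition}\label{prop:regular}
If some blow-up $u_0$ is convex and $K_0$ has non-empty interior, then $0$ is a regular point.
\end{proposition}
\begin{proof}
Choose a ball $\overline B_\tau(-\xi)\subset K_0$. As $0\in\partial K_0$ we have $|\xi|\ge\tau$. Convexity gives $\nabla u_0(x)\cdot(x-y)\ge u_0(x)\ge0$ for all $y\in K_0$. Letting $y$ range over this ball, and then taking $y=0$, we obtain
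$$\nabla u_0\cdot(x+\xi)\ge\tau|\nabla u_0|\quad\text{ and }\quad u_0\le|x|\,|\nabla u_0|.$$
Therefore
\begin{equation}\label{eq:mono0}
\partial_eu_0\ge\tfrac\tau2|\nabla u_0|\ge u_0\quad\text{ on }\overline B_{\tau/4},\text{ for all }e\in E:=\overline B_{\tau/4}(\xi).
\end{equation}
Let $r$ be a small member of the sequence defining $u_0$. Let $L$ and $K$ now refer to the rescaled solution $u_r$, and set
$$g_{e,h}:=h^{-1}D_{he}u_r-u_r\quad\text{ for }e\in E\text{ and }h>0.$$

\noindent{\bf Claim I: }For $r$ and $h$ sufficiently small, $g_{e,h}\ge0$ on $\overline B_{\tau/8}$ for all $e\in E$.\\

We have $g_{e,h}\ge0$ on $K$, and $Lg_{e,h}\le\Lambda r|e|-\lambda\le-\lambda/2$ for small $r$. As $r,h\to0$, the functions $g_{e,h}$ converge to $\partial_eu_0-u_0$ uniformly on $\overline B_{\tau/4}$ and uniformly in $e$. This limit is non-negative by \eqref{eq:mono0}. So Lemma \ref{lem:barrier}, with $\rho=\tau/8$, gives the claim.\\

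Fix such an $r$ and write $u$ for $u_r$. Letting $h\to0$ we get
\begin{equation}\label{eq:mono}
\partial_eu\ge u\ \text{ for all }e\in E,\quad\text{ that is, }\quad\partial_\xi u\ge u+\tfrac\tau4|\nabla u|\quad\text{ on }B_{\tau/8}.
\end{equation}

\noindent{\bf Claim II: }There is a constant $A$ such that for all small $y$,
\begin{equation}\label{eq:second}
D_y^2u\ge-A|y|^2\,\partial_\xi u\quad\text{ at every point of }B_{\tau/16}.
\end{equation}

Let $g=|y|^{-2}D_y^2u+Ag_{\xi,h}$. Then $g\ge0$ on $K$ and $Lg\le\Lambda-A\lambda/2$. By Claim I we have $g\ge-\Lambda$ on $\overline B_{\tau/8}$. So once $A$ is large in terms of $\lambda,\Lambda,\tau$, Lemma \ref{lem:barrier} with $\rho=\tau/16$ gives $g\ge0$ on $B_{\tau/16}$. Letting $h\to0$ proves Claim II.\\

Rotate so that $\xi$ points along the positive $x_N$-axis, and let $V$ be the open cone generated by $\Int E$. By \eqref{eq:mono}, $u$ is non-decreasing in every direction of $V$. Since $0\in K\cap\overline\Omega$, it follows that within $B_{\tau/16}$ we have $u=0$ on $-V$ and $u>0$ on $V$. Choose a closed cylinder $Z=\overline{B'}\times[-l,l]\subset B_{\tau/16}$ about the origin, with top in $V$ and bottom in $-V$.

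For small $s>0$, \eqref{eq:mono} and the implicit function theorem give
$$\{u\le s\}\cap Z=\{x_N\le f_s(x')\},$$
where $f_s$ is $\mathcal C^{1,1}$ and $|\nabla f_s|\le4|\xi|/\tau$. Suppose $f_s$ is twice differentiable at $x'$. For a unit vector $p$ put $x=(x',f_s(x'))$ and $y=h(p,\partial_pf_s(x'))$. The points $x\pm y$ lie at height $-\frac12h^2\partial_p^2f_s(x')+o(h^2)$ above the graph of $f_s$. As $u$ is $\mathcal C^1$,
$$D_y^2u(x)=-h^2\,\partial_Nu(x)\,\partial_p^2f_s(x')+o(h^2).$$
Since $\partial_\xi u=|\xi|\partial_Nu>0$ at $x$, inequality \eqref{eq:second} gives
$$\partial_p^2f_s(x')\le A|\xi|\,(1+16|\xi|^2/\tau^2)=:2c.$$
Thus $f_s-c|x'|^2$ is concave, with $c$ independent of $s$. As $s\searrow0$ the $f_s$ decrease to a Lipschitz function $f$ with the same property, and $K\cap Z=\{x_N\le f(x')\}$.
\end{proof}

\subsection{Synthesis}

\begin{proof}[Proof of the Main Theorem]
If $K$ is not thin at $x_0$, then $x_0$ is regular by Propositions \ref{prop:reduction} and \ref{prop:regular}. The two alternatives exclude each other, since the density of $K$ is positive in the first and zero in the second. The regular points are clearly open in $\partial K$, so the singular set is closed. The bound on its dimension is Lemma \ref{lem:thin}, applied to a family consisting of one set.
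\end{proof}

\section{The Free Boundary in the Complex Case}\label{sec:complex}

\subsection{Classification of blow-ups}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
After a complex affine change of coordinates, $x_0=0$ and $\phi_0-|z|^2$ is pluriharmonic. We use $\cdot$ for the real inner product on $\C^n$. Since $K$ is the region below a semiconcave graph, the sets $r^{-1}K$ converge as $r\to0$ to a closed convex cone $\hat C\neq\C^n$ with non-empty interior.

Let $u_0$ be any blow-up. It is convex by \eqref{eq:density} and Corollary \ref{cor:convex}. We have $\Int K_0\subset\hat C\subset K_0$ and $K_0$ is convex, so $K_0=\hat C$. As $\psi_0$ is plurisubharmonic, the Laplacian of $u_0$ along complex lines is at most $4$. Together with convexity this gives $0\le\Hess u_0\le4\Id$, and so
\begin{equation}\label{eq:upper}
u_0\le2\dist(\cdot,\hat C)^2.
\end{equation}
Let $\mathcal N$ be the set of outer unit normals at those points of $\partial\hat C$ where the supporting hyperplane is unique. By \cite[Theorem 18.8]{Rock},
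\begin{equation}\label{eq:tangent}
\hat C=\{z:\nu\cdot z\le0\text{ for all }\nu\in\mathcal N\}.
\end{equation}

\noindent{\bf Claim I: }For $\nu\in\mathcal N$ we have $u_0(z)\ge2(\nu\cdot z)_+^2$.\\

Let $\nu$ be the unique normal at $y\in\partial\hat C$. For $t\ge0$ the function $t\mapsto u_0(z+ty)$ is convex, and it is bounded by \eqref{eq:upper}. Hence it is non-increasing. By Lemma \ref{lem:limits}, its limit $u_1\le u_0$ as $t\to\infty$ gives another solution $\phi_0-u_1$.

The convex function $u_1\ge0$ vanishes on the closure of $\bigcup_t(\hat C-ty)$, which is the half-space $\{\nu\cdot z\le0\}$. Hence $u_1=\chi(\nu\cdot z)$ for a convex function $\chi$. Applying \eqref{eq:nondeg} to $u_0$ at the points $ty$ shows that $\chi(s)>0$ for $s>0$. There the equation reads $2-\chi''/2=0$. Thus $\chi(s)=2s_+^2$, proving the claim.\\

\noindent{\bf Claim II: }For $\nu,\nu'\in\mathcal N$ we have $i\nu\cdot\nu'=0$.\\

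On the half-plane $\Re\zeta>0$ the function $u_0(\zeta\nu)-2(\Re\zeta)^2$ is superharmonic. It is non-negative by Claim I, and it vanishes on the positive real axis by \eqref{eq:upper}. So it vanishes identically. By continuity $u_0(\pm i\nu)=0$. Thus $\pm i\nu\in\hat C$, and the claim follows from \eqref{eq:tangent}.\\

By Claim II the real span of $\mathcal N$ is isotropic, so after a unitary change of coordinates it lies in $\R^n$. Then $\hat C=C+i\R^n$ for a closed convex cone $C\subsetneq\R^n$ with non-empty interior. These coordinates depend only on $\hat C$. By \eqref{eq:upper} and convexity, $u_0$ depends only on $x=\Re z$.

Put $g(x)=2|x|^2-u_0(x)$, which differs from $\psi_0$ by a pluriharmonic function. Then $g$ is convex, and $\det\Hess g=0$ almost everywhere off $C$. As $\nabla g$ is Lipschitz, the set $\nabla g(\R^n\setminus C)$ has measure zero. On $C$ we have $\nabla g(x)=4x$, so $\nabla g(C)=C$.

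Let $D$ be the convex set on which the Legendre transform of $g$ is finite. Then $\Int D\subset\nabla g(\R^n)\subset D$. In particular $D$ contains $C$, and the open set $\Int D\setminus C$ has measure zero, so is empty. It follows that $D=C$.

Hence for each $x$ there is an $x'\in C$ with $\nabla g(x)=4x'=\nabla g(x')$. By convexity $g(x)=g(x')+4x'\cdot(x-x')$, which says that
$$u_0(x)=2|x-x'|^2\ge2\dist(x,C)^2.$$
With \eqref{eq:upper}, this shows that every blow-up equals $2\dist(\Re z,C)^2$, which is the asserted expansion. That every cone occurs was seen in Section \ref{ex:I}.
\end{proof}

\subsection{Equilibrium sets}

Let $M$ be a compact connected K\"ahler manifold and $dd^c=\frac i{2\pi}\partial\bar\partial$. Let $\alpha$ be a smooth closed real $(1,1)$-form whose class is K\"ahler. For a function $f$ on $M$, write $P_\alpha(f)$ for the supremum of the $\alpha$-plurisubharmonic functions lying below $f$. We use the following known result, in which the equation is due to Bedford-Taylor.

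\begin{theorem}[Berman for integral classes \cite{Berman}, Tosatti \cite{Tosatti}, Chu-Zhou \cite{ChuZhou}]\label{thm:C11}
If $f$ is smooth then $P_\alpha(f)\in\mathcal C^{1,1}(M)$, and $(\alpha+dd^cP_\alpha(f))^n=0$ on $\{P_\alpha(f)<f\}$.
\end{theorem}

\begin{corollary}[Boundary of the equilibrium set]\label{cor:equilibrium}
Let $f$ be smooth and $K=\{P_\alpha(f)=f\}$. Then the Main Theorem and Theorem \ref{thm:blowup} apply to $K$, in holomorphic charts, on the open set where $\alpha+dd^cf>0$.
\end{corollary}
\begin{proof}
Write $\alpha=dd^cg$ locally. Then $g+P_\alpha(f)$ is a solution for $\mathcal P^{\C}$ with obstacle $g+f$.
\end{proof}

The equilibrium measure is $\mathbf 1_K(\alpha+dd^cf)^n$, so this open set carries all of its mass.

\subsection{The Hele-Shaw flow}\label{sec:HS}

Let $\pi:\tilde M\to M$ be the blow-up along $Y$. Let $s$ be a section defining the divisor $\pi^{-1}(Y)$, and let $\Theta$ be the curvature form of a smooth hermitian metric on the associated line bundle. The \emph{Seshadri constant} $t_*\in(0,\infty)$ is the supremum of those $t$ for which the class of $\alpha_t:=\pi^*\omega-t\Theta$ is K\"ahler. This class is K\"ahler for all $0<t<t_*$, and from the definitions
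$$\pi^*\psi_t=t\log|s|^2+P_{\alpha_t}(-t\log|s|^2).$$

Fix a small closed ball away from $\pi^{-1}(Y)$. The $\alpha_t$-plurisubharmonic functions lying below $-t\log|s|^2$ on this ball are uniformly bounded above on $\tilde M$. So the obstacle can be smoothly truncated at a large height without changing its envelope or the contact set. By Theorem \ref{thm:C11}, if $\omega=dd^c\phi$ on a chart in $M\setminus Y$, then $\phi+\psi_t$ is a solution with obstacle $\phi$ and contact set $K_t$. As $K_t$ is compact and disjoint from $Y$, this proves the first statement of Theorem \ref{thm:HS}.

\begin{lemma}[Lower bound on the speed]\label{lem:speed}
For each $t\in(0,t_*)$ there is a $c_t>0$ such that
$$\dist(\partial K_t,K_{t'})\ge c_t(t'-t)\quad\text{ for }t<t'<t_*.$$
\end{lemma}
\begin{proof}
Write $w_t=-\psi_t$. By taking convex combinations of competitors, $t\mapsto w_t$ is convex. Since $w_0=0$, we get $w_{t'}\ge(t'/t)w_t$ for $t'>t$.

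Work in a coordinate ball $B_{3\rho}\Subset M\setminus Y$, and let $L$ be the linearised operator of $\phi+\psi_t$. For constants $A,B$ and small $y\ne0$, consider on $\overline B_{2\rho}$ the function
$$g:=|y|^{-1}\big(w_{t+A|y|}(\cdot+y)-w_t\big)-Bw_t.$$
It is non-negative on $K_t$. As $\phi+\psi_{t+A|y|}$ is plurisubharmonic,
$$Lg\le|y|^{-1}LD_y\phi-BL\phi\le-1$$
once $B$ is large in terms of $\phi$. Moreover, for fixed $A$ we have uniformly as $y\to0$
$$g\ge(A/t-B)w_t-|\nabla w_t|-o(1).$$
Since $\nabla w_t$ is continuous and vanishes where $w_t$ does, we can fix $A$ so large that $(A/t-B)w_t-|\nabla w_t|\ge-\rho^2/8$. Lemma \ref{lem:barrier} then gives $g\ge0$ on $B_\rho$ for all small $y$. In particular
$$x\in\Omega_t\cap B_\rho\quad\Longrightarrow\quad x+y\in\Omega_{t+A|y|}.$$

Now suppose $x\in\partial K_t\cap B_\rho$ and $x'\in K_{t'}$ are sufficiently close. Approximating $x$ by points of $\Omega_t$ shows that $t'-t\le A|x-x'|$. The lemma follows, since finitely many such balls cover $\partial K_t$ and $t'-t$ is bounded.
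\end{proof}

We will use Eilenberg's inequality \cite[Theorem 7.7]{Mattila}. It says that if $H$ is a Lipschitz function on an arbitrary set $S\subset\R^N$ and $1\le p\le N$, then
\begin{equation}\label{eq:eilenberg}
\int^*\mathcal H^{p-1}(S\cap H^{-1}(t))\,dt\le c\,\mathcal H^p(S),
\end{equation}
where $c$ depends on the Lipschitz constant.

\begin{proof}[Proof of Theorem \ref{thm:HS}]
Let $\Sigma_t$ be the singular set of $K_t$. The sets $K_t$ are nested. So Lemma \ref{lem:thin}, applied in finitely many charts, shows that $\Sigma:=\bigcup_{0<t<t_*}\Sigma_t$ has dimension at most $2n-1$.

For $j\in\mathbb N$ let $Z_j$ be the union of the $\partial K_t$ over those $t$ with $c_t\ge1/j$. By Lemma \ref{lem:speed}, the function equal to $t$ on $\partial K_t$ is well defined and Lipschitz on $Z_j$. Apply \eqref{eq:eilenberg} in charts with $S=Z_j$ and $p=2n$, and take the union over $j$. This gives $\mathcal H^{2n-1}(\partial K_t)<\infty$ for almost every $t$. Doing the same with $S=Z_j\cap\Sigma$ and a sequence $p\searrow2n-1$ gives $\dim\Sigma_t\le2n-2$ for almost every $t$.
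\end{proof}

\subsection{Geodesics}

Let $\varphi_0,\varphi_1$ be smooth K\"ahler potentials on $(M,\omega)$, and let $(\varphi_t)_{0\le t\le1}$ be the weak geodesic joining them. Locally this solves the equation of the product subequation $\mathcal P^{\C}\#\mathcal P$. By \cite{CTW} it is $\mathcal C^{1,1}$ on $[0,1]\times M$, so its initial velocity $\dot\varphi_0$ is Lipschitz.

\begin{corollary}[Level sets of the initial velocity]\label{cor:geodesic}
For almost every $\tau\in\R$, the boundary of $\{\dot\varphi_0\ge\tau\}$ consists of regular points, apart from a closed set of Hausdorff dimension at most $2n-2$.
\end{corollary}
\begin{proof}
Kiselman's minimum principle \cite{Kiselman} gives the identity \cite{DR}
$$\hat\varphi_\tau:=\inf_{0\le t\le1}(\varphi_t-t\tau)=P_\omega(\min\{\varphi_0,\varphi_1-\tau\}).$$
Since $\varphi_t$ is convex in $t$, we have $\{\hat\varphi_\tau=\varphi_0\}=\{\dot\varphi_0\ge\tau\}$.

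By Sard's theorem we may assume $\tau$ is a regular value of $\varphi_1-\varphi_0$. At a point of the crease $\{\varphi_0=\varphi_1-\tau\}$, the mean of the obstacle over a sphere of radius $r$ is smaller than its value by an amount of order $r$. So the sub-mean inequality prevents contact there. The obstacle can therefore be smoothed near the crease without changing the envelope or the contact set, and Corollary \ref{cor:equilibrium} applies near $\{\dot\varphi_0\ge\tau\}$.

These sets are nested, and their boundaries lie in the level sets of the Lipschitz function $\dot\varphi_0$. We conclude as before from Lemma \ref{lem:thin} and \eqref{eq:eilenberg}.
\end{proof}

\appendix

\section{Thin Sets}\label{appendix}

\begin{lemma}\label{lem:thin}
Let $\mathcal K$ be a family of subsets of $\R^N$ that is totally ordered by inclusion. Let $S$ be a set such that each $x\in S$ belongs to some $K_x\in\mathcal K$ that is thin at $x$. Then $S$ has Hausdorff dimension at most $N-1$.
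\end{lemma}
\begin{proof}
Fix $\epsilon\in(0,1)$. Let $S_j$ be the set of $x\in S$ such that, for all $r\le3/j$, the set $K_x\cap B_r(x)$ lies within $\epsilon r$ of a hyperplane. Then $S=\bigcup_jS_j$.

Let $B$ be a ball of radius $r\le1/j$, and let $P\subset S_j\cap B$ be a non-empty finite set whose points are at least $\epsilon r$ apart. Choose $x\in P$ with $K_x$ largest. Then $P\subset K_x\cap B_{3r}(x)$, so $P$ lies within $3\epsilon r$ of a hyperplane. Comparing volumes, $P$ has at most $c_N\epsilon^{1-N}$ elements. Taking $P$ maximal, we see that $S_j\cap B$ is covered by at most $c_N\epsilon^{1-N}$ balls of radius $\epsilon r$.

Iterating, it is covered by at most $(c_N\epsilon^{1-N})^k$ balls of radius $\epsilon^kr$ for every $k$. Hence each $S_j$, and so also $S$, has dimension at most
$$N-1+\frac{\log c_N}{\log(1/\epsilon)}.$$
Letting $\epsilon\to0$ completes the proof.
\end{proof}

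\end{document}
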